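# Zamolodchikov's higher equations of motion at all levels and all couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the bulk higher equations of motion of probabilistic Liouville conformal field theory for every Kac label $(r,s)$ and every $\gamma\in(0,2)$, with the constant predicted by Al. Zamolodchikov. The best previous result, due to Baverez and Wu, covers level 2. Our theorem also settles their critical case $\gamma=\sqrt2$. It corrects their $(2,1)$ equation for $\gamma>\sqrt2$, whose right-hand side is not zero.

## 1. Introduction

### 1.1 Setting

Fix $\gamma\in(0,2)$ and $\mu>0$, and put
$$b=\frac\gamma2,\quad Q=b+\frac1b,\quad \Delta_\alpha=\frac\alpha2\Big(Q-\frac\alpha2\Big),\quad \alpha_{r,s}=Q-rb-\frac sb,$$
$$\ell(x)=\frac{\Gamma(x)}{\Gamma(1-x)},\qquad \hat\mu=\pi\mu\,\ell(b^2).$$

Let $X$ be the Gaussian field on the unit disc $\mathbb D$ with covariance $-\log|x-x'|$. Let $\varphi$ be its boundary value, $\mathbb P$ the law of $\varphi$, and $\mathbb E_\varphi$ the conditional expectation given $\varphi$. Write $:\!e^{Y}\!:\;=e^{Y-\operatorname{Var}(Y)/2}$, and let $M(dx)=\;:\!e^{\gamma X(x)}\!:dx$ be the multiplicative chaos measure.

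The Hilbert space is $\mathcal H=L^2(dc\otimes\mathbb P)$, with $c\in\mathbb R$. We also use the spaces $\mathcal H_\beta=e^{\beta|c|}\mathcal H$, with norm $\|u\|_\beta=\|e^{-\beta|c|}u\|$.

For $\alpha<Q$ the primary state is the strictly positive function
$$\Psi_\alpha(c,\varphi)=e^{(\alpha-Q)c}\,\mathbb E_\varphi\Big[\exp\Big(-\mu e^{\gamma c}\int_{\mathbb D}|x|^{-\gamma\alpha}M(dx)\Big)\Big].\tag{1}$$

For a partition $\nu=(\nu_1\ge\dots\ge\nu_k)$, write $L_{-\nu}=L_{-\nu_k}\cdots L_{-\nu_1}$. The paper [BGKRV] constructs two commuting Virasoro representations $\mathbf L_n,\tilde{\mathbf L}_n$ of central charge $1+6Q^2$. It shows that $\Psi_\alpha$ and its descendants $\Psi_{\alpha,\nu,\tilde\nu}=\mathbf L_{-\nu}\tilde{\mathbf L}_{-\tilde\nu}\Psi_\alpha$ are entire in $\alpha$. We write $\Psi_\alpha[A,A']$ for the bilinear extension of $\Psi_\alpha[L_{-\nu},L_{-\tilde\nu}]=\Psi_{\alpha,\nu,\tilde\nu}$.

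For $r,s\ge1$, let $D_{r,s}=L_{-1}^{rs}+\cdots$ be the operator that creates the level-$rs$ singular vector in the Verma module of weight $\Delta_{\alpha_{r,s}}$. For example, $D_{2,1}=L_{-1}^2+b^2L_{-2}$. The higher equations of motion compute
$$\Xi_{r,s}=D_{r,s}\tilde D_{r,s}\Psi'_{\alpha_{r,s}}:=\partial_\alpha\Psi_\alpha[D_{r,s},D_{r,s}]\Big|_{\alpha=\alpha_{r,s}}.$$

### 1.2 Previous results

Zamolodchikov [Z] predicted that $\Xi_{r,s}$ is an explicit multiple of $\Psi_{\alpha_{-r,s}}$. He obtained the constant by testing this relation on the DOZZ formula.

Baverez and Wu [BW1, Theorem 1.1] proved the prediction for $(r,s)=(1,2)$, and for $(r,s)=(2,1)$ when $\gamma<\sqrt2$. For $\gamma>\sqrt2$ they state that $\Xi_{2,1}=0$. They leave three questions open:

1. the case $\gamma=\sqrt2$;
2. general $(r,s)$;
3. whether some probabilistic model satisfies the analytically continued $(2,1)$ equation for $\gamma>\sqrt2$.

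The same authors proved in [BW2] that $D_{r,s}\Psi_{\alpha_{r,s}}=0$ for all $r,s$. Boundary equations at level 2 are studied in [BW1] and by Cerclé [Ce]. I know of no earlier proof of a bulk equation at level $rs\ge3$.

### 1.3 The result

Put
$$\Pi_{r,s}=\prod_{\substack{|j|<r,\ |k|<s\\ (j,k)\ne(0,0)}}\Big(jb+\frac kb\Big),\qquad \Theta_\alpha=\ell\big(b(Q-\alpha)\big)\Psi_\alpha .$$
The singularities of $\alpha\mapsto\Theta_\alpha$ are removable (see §2.3).

**Theorem 1.** *Let $\gamma\in(0,2)$, $\mu>0$ and $r,s\ge1$. Then*
$$\Xi_{r,s}=\hat\mu^{\,r}\,b^{1+2r-2s}\,\Pi_{r,s}\;\Theta_{\alpha_{-r,s}}.\tag{2}$$
*Equivalently, in terms of the probabilistic states (1) and $\Psi'_Q=\lim_{\alpha\uparrow Q}\Psi_\alpha/(\alpha-Q)$,*
$$\Xi_{r,s}=\Pi_{r,s}\times\begin{cases}\hat\mu^{\,r}\,b^{2r-2s+1}\,\ell(s-rb^2)\,\Psi_{\alpha_{-r,s}},&\gamma^2<4s/r,\\[2pt] -\hat\mu^{\,r}\,b^{2r-2s}\,\Psi'_Q,&\gamma^2=4s/r,\\[2pt] \hat\mu^{\,s/b^2}\,b^{2r-2s-1}\,\ell(r-sb^{-2})\,\Psi_{\alpha_{r,-s}},&\gamma^2>4s/r.\end{cases}\tag{3}$$

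The constant is Zamolodchikov's. The identities hold almost everywhere, hence also in the weighted form domains used in [BW1]. The proof also gives a new proof of the null-vector relations of [BW2]:
$$\Psi_{\alpha_{r,s}}[D_{r,s},A]=\Psi_{\alpha_{r,s}}[A,D_{r,s}]=0\quad\text{for all }A.\tag{4}$$
By (4), $\Xi_{r,s}$ does not change if the coefficients of $D_{r,s}$ are allowed to vary with $\alpha$, as they do in [BW1].

Since $\Pi_{1,2}=-b^{-2}$ and $\Pi_{2,1}=-b^2$, the first line of (3) recovers both nonzero formulas of [BW1, Theorem 1.1]. For $\gamma=\sqrt2$ we get $\Xi_{2,1}=\frac14\pi^2\mu^2\Psi_Q'$. For $\sqrt2<\gamma<2$ we get
$$\Xi_{2,1}=-\frac{\gamma^3}{8}\,\hat\mu^{4/\gamma^2}\,\ell\Big(2-\frac4{\gamma^2}\Big)\,\Psi_{\frac4\gamma-\frac\gamma2}<0 .$$

**This contradicts the value $0$ stated in [BW1].** The argument there integrates a fusion bound containing $|w_1-w_2|^{-\gamma^2}$ across the diagonal $w_1=w_2$. This happens in the region called $\mathcal D_0$, in the computation of the residue of $\mathcal I_{2,(1,1),(1,1)}$. That factor is not integrable when $\gamma^2\ge2$, so the step fails.

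Theorem 1 thus answers the three questions above for the bulk theory. The model asked for in the third is Liouville theory itself. We do not treat the boundary equations.

### 1.4 Method

We study a state with two primary insertions, at $0$ and $z$, as a function of their total weight $\sigma$. For $\sigma>Q$ the conformal bootstrap expands it as $z\to0$. Continuing to $\sigma<Q$ produces discrete terms whose coefficients have poles in $\sigma$. The state is entire in $\sigma$, so the poles must cancel. At $\sigma=\alpha_{r,s}$ this cancellation is (2).

Discrete terms go back to [ZZ]. The link between the higher equations and residues of conformal blocks, and pole cancellations of this kind, are familiar in physics [Z, Ri]. The difficulty in making this rigorous is that the continued expansion is not known to converge. We show, with the two-constants theorem, that it is still a valid asymptotic expansion. This proves (2) for generic $\gamma$, and a continuity argument covers the rest.

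## 2. Quoted results

Write $(u,F)=\int\mathbb E[uF]\,dc$ and $\langle u,F\rangle=(u,\bar F)$. A *test function* is a bounded measurable $F(c,\varphi)$ with compact support in $c$.

### 2.1 The Virasoro algebra

Let $\mathsf G_n(\Delta)$ be the Gram matrix of the basis $(L_{-\nu})_{|\nu|=n}$ of the Verma module of weight $\Delta$. It is symmetric, polynomial in $\Delta$, and positive definite for $\Delta>0$. Define a linear form $v$, depending on $\alpha_1,\alpha_2,\Delta$, by
$$v(L_{-\nu})=\prod_{j}\Big(\nu_j\Delta_{\alpha_2}-\Delta_{\alpha_1}+\Delta+\sum_{i<j}\nu_i\Big).$$

**(V1)** (Kac, Feigin–Fuchs; see [Y, §1].) The determinant $\det\mathsf G_n(\Delta)$ is a nonzero constant times $\prod_{j,k\ge1,\ jk\le n}(\Delta-\Delta_{\alpha_{j,k}})^{p(n-jk)}$, where $p$ counts partitions. The coefficient vector $d$ of $D_{r,s}$ lies in $\ker\mathsf G_{rs}(\Delta_{\alpha_{r,s}})$. Its entries are Laurent polynomials in $b^2$.

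**(V2)** (Conjectured in [Z] and proved by Yanagida [Y]; his $t$ is $-b^{-2}$.)
$$d^{T}\,\mathsf G_{rs}'(\Delta_{\alpha_{r,s}})\,d=2\prod_{\substack{1-r\le j\le r,\ 1-s\le k\le s\\ (j,k)\neq(0,0),(r,s)}}\Big(jb+\frac kb\Big).$$

**(V3)** (The Feigin–Fuchs projection formula [FF]; see also [Ke].) Put $a_i=Q-\alpha_i$. At $\Delta=\Delta_{\alpha_{r,s}}$,
$$v(D_{r,s})^2=\prod_{j,k}\Big(\frac{a_1+a_2+jb+k/b}{2}\Big)^2\Big(\frac{a_1-a_2+jb+k/b}{2}\Big)^2,$$
where $j=1-r,3-r,\dots,r-1$ and $k=1-s,3-s,\dots,s-1$.

### 2.2 Liouville theory

On the unit circle, $X(e^{-t}\,\cdot)=B_t+\varphi_t$. Here $B$ is a standard Brownian motion, and $(\varphi_t)$ is an independent stationary Markov process with $\varphi_0=\varphi$.

**(L1) Hamiltonian** [GKRV, §§4–5]. Let $\mathbf H$ be the Liouville Hamiltonian and $K=\mathbf H-Q^2/2$. Then $K$ is self-adjoint and nonnegative, and
$$e^{-tK}u=\mathbb E_\varphi\big[u(c+B_t,\varphi_t)\,e^{-\mu e^{\gamma c}Z_t}\big],\qquad Z_t=\int_{e^{-t}<|x|<1}|x|^{-\gamma Q}M(dx).$$
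Its quadratic form is the closure of $\frac12\|\partial_cu\|^2+\int q_c(u(c,\cdot))\,dc$, where each $q_c$ is a nonnegative form in the variable $\varphi$.

**(L2) Descendants** [BGKRV, Theorem 1.2]. For every $\beta>0$, the map $\alpha\mapsto\Psi_\alpha[A,A']$ is holomorphic on $|\operatorname{Re}\alpha-Q|<\beta$ with values in $\mathcal H_\beta$. The operators $\mathbf L_{-n}$ and $\tilde{\mathbf L}_{-n}$ act on it by left multiplication on $A$ and $A'$ respectively. As meromorphic functions of $a$,
$$\Psi_{Q+a}[A,A']=R(Q+a)\,\Psi_{Q-a}[A,A'],\qquad R(Q+a)=-\hat\mu^{-a/b}\frac{\Gamma(ba)\Gamma(a/b)}{\Gamma(-ba)\Gamma(-a/b)}.\tag{5}$$

**(L3) Long-time limit** [GKRV, Proposition 7.2]. Let $n=|\nu|+|\tilde\nu|$, and let $\chi$ be the free-field descendant with labels $(Q-a,\nu,\tilde\nu)$. It is a polynomial in $a$, $Q$ and finitely many Fourier modes of $\varphi$, and it satisfies $\mathbb E_\varphi[\chi(\varphi_t)]=e^{-nt}\chi$. For large real $a$, in a weighted $L^2$ space,
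$$\Psi_{Q-a,\nu,\tilde\nu}=\lim_{t\to\infty}e^{-t(a^2-2n)/2}\,e^{-tK}(e^{-ac}\chi).$$

**(L4) Plancherel formula** [GKRV]; see [BGKRV, §1.3]. For $u,u'\in\mathcal H$,
$$\langle u,u'\rangle=\frac1{2\pi}\sum_{\substack{|\nu|=|\nu'|\\|\tilde\nu|=|\tilde\nu'|}}\int_0^\infty\langle u,\Psi_{Q+iP,\nu,\tilde\nu}\rangle\langle\Psi_{Q+iP,\nu',\tilde\nu'},u'\rangle\,\mathsf G^{-1}(\nu,\nu')\,\mathsf G^{-1}(\tilde\nu,\tilde\nu')\,dP,$$
with the Gram matrices evaluated at $\Delta_{Q+iP}$.

**(L5) Two insertions** [GKRV, (7.37)], which rests on the DOZZ theorem [KRV]. For $\alpha_1,\alpha_2<Q$ and $0<|z|<1$, with $X_\epsilon$ the circle average, let
$$U(z)=\lim_{\epsilon\to0}e^{(\alpha_1+\alpha_2-Q)c}\,\mathbb E_\varphi\big[:\!e^{\alpha_1X_\epsilon(0)}\!:\;:\!e^{\alpha_2X_\epsilon(z)}\!:\,e^{-\mu e^{\gamma c}M(\mathbb D)}\big].$$
Without the insertion at $z$, this limit is $\Psi_{\alpha_1}$. If $\alpha_1+\alpha_2>Q$, then $U(z)\in\mathcal H$, and with $\Delta=\Delta_{Q+iP}$,
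$$\langle U(z),\Psi_{Q+iP,\nu,\tilde\nu}\rangle=\tfrac12C^{\rm DOZZ}(\alpha_1,\alpha_2,Q-iP)\,v(L_{-\nu})v(L_{-\tilde\nu})\,z^{|\nu|}\bar z^{|\tilde\nu|}|z|^{2(\Delta-\Delta_{\alpha_1}-\Delta_{\alpha_2})}.$$
Here, with $\kappa=\hat\mu\,b^{2-2b^2}$ and $\bar\alpha=\alpha_1+\alpha_2+\alpha_3$,
$$C^{\rm DOZZ}(\alpha_1,\alpha_2,\alpha_3)=\kappa^{\frac{2Q-\bar\alpha}{2b}}\frac{\Upsilon'(0)}{\Upsilon(\frac{\bar\alpha}2-Q)}\prod_{i=1}^3\frac{\Upsilon(\alpha_i)}{\Upsilon(\frac{\bar\alpha}2-\alpha_i)}.$$

### 2.3 The function $\Upsilon$

Let $\Lambda=\{2jb+2k/b: j,k\in\mathbb Z_{\ge0}\}$. The entire function $\Upsilon(x)$ vanishes exactly when $2x\in(-\Lambda)\cup(2Q+\Lambda)$. These zeros are simple if $b^2\notin\mathbb Q$. It satisfies
$$\Upsilon(Q-x)=\Upsilon(x),\qquad \Upsilon(x+b)=\ell(bx)\,b^{1-2bx}\,\Upsilon(x),\tag{6}$$
and the second relation also holds with $b$ replaced by $1/b$. For $|\operatorname{Re}\xi|<Q/2$,
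$$\log\Upsilon(\tfrac Q2+\xi)=\int_0^\infty\Big(\xi^2e^{-u}-\frac{\sinh^2(\xi u/2)}{\sinh(bu/2)\sinh(u/2b)}\Big)\frac{du}u .$$
Splitting the integral at $u=1/|\xi|$ gives $\xi^2\log|\xi|+O(|\xi|^2)$ for large $\xi$ with $|\operatorname{Re}\xi|\le b/2$. By (6) and Stirling's formula, in every vertical strip,
$$\log|\Upsilon(x)|=-(\operatorname{Im}x)^2\log|\operatorname{Im}x|+O\big((\operatorname{Im}x)^2\big)\qquad(|\operatorname{Im}x|\ge1).\tag{7}$$

We will use $\ell(x)\ell(1-x)=1$ and $\ell(x+1)=-x^2\ell(x)$. With (6), the second identity gives
$$\Upsilon(x)\Upsilon(x+Q)=-x^2\,\Upsilon(x+b)\Upsilon(x+1/b).\tag{8}$$

The shift relations also give $R(Q+a)=\kappa^{-a/b}\Upsilon(-a)/\Upsilon(a)$. So (5) says that
$$\kappa^{\alpha/2b}\,\Upsilon(\alpha-Q)\,\Psi_\alpha[A,A']\quad\text{is invariant under }\alpha\mapsto2Q-\alpha.\tag{9}$$

Finally, (5) gives
$$\Theta_{Q+a}=\hat\mu^{-a/b}\,b^{-2}\,\ell(a/b)\,\Psi_{Q-a}.$$
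Hence $\Theta$ has no poles to the right of $Q$. Since $R(Q)=-1$, we have $\Psi_Q=0$ and $\Theta_Q=-\Psi'_Q/b$. Thus $\Theta$ is entire, and (2) is equivalent to (3).

## 3. Cancellation of poles

In §§3–4 we assume that $b$ is transcendental. We fix $y\in(0,Q)$ transcendental over $\mathbb Q(b)$, and take $\alpha_2=y$ and $\alpha_1=\sigma-y$. Put
$$\mathsf C(\sigma,\alpha)=C^{\rm DOZZ}(\sigma-y,y,2Q-\alpha)=\frac{\kappa^{\frac{\alpha-\sigma}{2b}}\,\Upsilon'(0)\Upsilon(\sigma-y)\Upsilon(y)\Upsilon(\alpha-Q)}{\Upsilon(\frac{\sigma-\alpha}2)\,\Upsilon(\frac{\alpha-\sigma}2+y)\,\Upsilon(\frac{\alpha+\sigma}2-Q)\,\Upsilon(\frac{\alpha+\sigma}2-y)} .$$

The denominator is invariant under $\alpha\mapsto2Q-\alpha$. It vanishes at the points $\alpha=\sigma+\lambda$ and at their mirror images $2Q-\sigma-\lambda$, where $\lambda$ belongs to
$$\Lambda^+=\Lambda\cup(2Q-2y+\Lambda)\quad\text{or}\quad\Lambda^-=(-2Q-\Lambda)\cup(-2y-\Lambda).$$
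Note that $\Lambda^+\subset[0,\infty)$ and $\Lambda^-\subset(-\infty,-2y]$. For non-real $\sigma$ all these poles are simple.

For $\lambda\in\Lambda^+$ define $c_\lambda(\sigma)=-\frac12\operatorname{Res}_{\alpha=\sigma+\lambda}\mathsf C(\sigma,\alpha)$. This is meromorphic in $\sigma$, with only real poles. For $2x\in\Lambda$,
$$c_{2x}(\sigma)=\kappa^{x/b}\,\frac{\Upsilon'(0)}{\Upsilon'(-x)}\,\frac{\Upsilon(\sigma-y)\,\Upsilon(y)}{\Upsilon(\sigma-y+x)\,\Upsilon(y+x)}\,\frac{\Upsilon(\sigma+2x-Q)}{\Upsilon(\sigma+x-Q)}.\tag{10}$$
In particular $c_0=1$.

Next define
$$w_n(\sigma,\alpha)=\sum_{|\nu|=|\nu'|=n}\mathsf G_n(\Delta_\alpha)^{-1}(\nu,\nu')\,v(L_{-\nu'})\,L_{-\nu},$$
with $v$ evaluated at $\Delta=\Delta_\alpha$. It is polynomial in $\sigma$ and rational in $\alpha$. Its poles lie among the *Kac points* $\alpha_{j,k}$ and $2Q-\alpha_{j,k}$ ($j,k\ge1$), which are real and at distance at least $Q$ from $Q$. The coefficients of the discrete terms are the meromorphic functions
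$$W_{\lambda,n,m}(\sigma)=c_\lambda(\sigma)\,\Psi_{\sigma+\lambda}\big[w_n(\sigma,\sigma+\lambda),\,w_m(\sigma,\sigma+\lambda)\big].$$

**Proposition 2.** *Let $\sigma_0<Q$, $E<Q^2/2$ and $h\in\mathbb Z$. Then*
$$\sum\operatorname*{Res}_{\sigma=\sigma_0}W_{\lambda,n,m}(\sigma)=0,$$
*where the finite sum is over $\lambda\in\Lambda^+$ and $n,m\ge0$ such that*
$$\sigma_0+\lambda<Q,\qquad 2\Delta_{\sigma_0+\lambda}+n+m=E,\qquad n-m=h.$$

*Proof.* Fix a test function $F$ and an angle $\theta$. For $t\ge1$ let $z=e^{-t+i\theta}$. For real $\sigma<Q+y$ put
$$f(\sigma,t)=|z|^{2\Delta_{\alpha_1}+2\Delta_{y}}\,(U(z),F).$$

**Step 1. The function $f$ is entire in $\sigma$ and grows at most exponentially in $t$.**

By the Cameron–Martin theorem, the insertion at $z$ replaces $X$ by $X-y\log|\cdot-z|$. Write $\mathbb E^z$ for expectation under this shifted law. Let $\tau=t+1$. The shift is harmonic in $e^{-\tau}\mathbb D$, so the Markov property holds in that disc.

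Condition on the field outside $e^{-\tau}\mathbb D$. Inside, $X(e^{-\tau}x)=B_\tau+X'(x)$, where $X'$ is a free field with boundary value $\varphi_\tau$. Moreover $M(e^{-\tau}\mathbb D)=e^{\gamma(B_\tau-Q\tau)}M'(\mathbb D)$, where $M'$ is the chaos of $X'$. The insertion at $0$ equals $e^{\alpha_1B_\tau-\alpha_1^2\tau/2}$ times the corresponding insertion for $X'$. With $c'=c+B_\tau-Q\tau$, integrating out $X'$ gives
$$(U(z),F)=e^{2\tau\Delta_{\alpha_1}}\int e^{(y-Q)c}\,\mathbb E^z\Big[F(c,\varphi)\,e^{-\mu e^{\gamma c}M(\mathbb D\setminus e^{-\tau}\mathbb D)}\,e^{Qc'}\,\Psi_{\alpha_1}(c',\varphi_\tau)\Big]dc .$$

The integral is a linear functional of $\Psi_{\alpha_1}$, and the functional does not depend on $\alpha_1$. Under $\mathbb E^z$, the variable $B_\tau$ is Gaussian with mean $yt$ and variance $\tau$, and is independent of $\varphi_\tau$. The law of $\varphi_\tau$ is $\mathbb P$ shifted by the smooth function $x\mapsto-y\log|1-e^{-1-i\theta}x|$. Its density is therefore in $L^2(\mathbb P)$ and does not depend on $t$.

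Bound the exponential of the chaos by $1$ and apply Cauchy–Schwarz. The functional then has norm at most $Ce^{Ct}$ on $\mathcal H_\beta$, with $C$ depending on $\beta$. By (L2), $f(\cdot,t)$ is entire, and on each bounded set of $\sigma$,
$$|f(\sigma,t)|\le Ce^{Ct}.\tag{11}$$

**Step 2. Expansion for $Q<\sigma<Q+y$.**

Put
$$\Phi_{n,m}(\sigma,\alpha)=\mathsf C(\sigma,\alpha)\,\big(\Psi_\alpha[w_n(\sigma,\alpha),w_m(\sigma,\alpha)],F\big).$$
By (9), this is invariant under $\alpha\mapsto2Q-\alpha$. Hence (L4) and (L5) give
$$f=\sum_{n,m\ge0}z^n\bar z^m f_{n,m},\qquad f_{n,m}(\sigma,t)=\frac1{8\pi i}\int_{Q+i\mathbb R}\Phi_{n,m}(\sigma,\alpha)\,e^{-2t\Delta_\alpha}\,d\alpha.\tag{12}$$

By (L5), the spectral components of $|z|^{2\Delta_{\alpha_1}+2\Delta_y}U(z)$ are their values at $t=1$ multiplied by $e^{-(t-1)(2\Delta_{Q+iP}+n+m)}$. Cauchy–Schwarz in (L4) therefore bounds the remainder
$$\mathcal E_J=f-\sum_{n+m\le J}z^n\bar z^mf_{n,m}$$
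by $Ce^{-J(t-1)}\|U(e^{-1+i\theta})\|$.

This norm is finite. By Step 1 it is a supremum of continuous functions of $\sigma$, hence lower semicontinuous. By Baire's theorem it is bounded on some nondegenerate closed interval $I\subset(Q,Q+y)$. Thus, for every $J$,
$$|\mathcal E_J(\sigma,t)|\le C_Je^{-Jt}\qquad(\sigma\in I).\tag{13}$$

**Step 3. Continuation of each term.**

We first control the tails of the integral (12) for $\sigma$ in a bounded subset of $\mathbb C$. In $\log|\mathsf C(\sigma,Q+iP)|$, the terms $P^2\log|P|$ given by (7) cancel. So $|\mathsf C(\sigma,Q+iP)|\le e^{C_0P^2}$ for large $|P|$.

By (L4) with $u=u'=\bar F$, each $|(\Psi_{Q+iP,\nu,\tilde\nu},F)|$ is at most a polynomial in $P$ times a function in $L^2(\mathbb R_+)$. The $w_n$ grow polynomially. Since $2\Delta_{Q+iP}=(Q^2+P^2)/2$, the tails converge uniformly for $t\ge t_0:=2C_0+1$ and are $O(e^{-tQ^2/2})$. The threshold $t_0$ does not depend on $n,m$. From now on $t\ge t_0$.

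The integral is holomorphic in the strip $Q<\operatorname{Re}\sigma<Q+y$. Continue it to the left through the upper half-plane. The poles with $\lambda\in\Lambda^-$ never reach the contour.

Let $\lambda\in\Lambda^+$. When $\operatorname{Re}\sigma$ passes $Q-\lambda$, the pole $\sigma+\lambda$ crosses the contour from right to left, and its mirror image crosses in the other direction. They cross at the distinct heights $\pm\operatorname{Im}\sigma$, so the contour can be deformed locally, away from the real axis. Their residues are opposite, so together they add $-4\pi i\operatorname{Res}_{\alpha=\sigma+\lambda}$ to the integral. Between crossings we obtain
$$f_{n,m}=\sum_{\substack{\lambda\in\Lambda^+\\ \operatorname{Re}\sigma+\lambda<Q}}(W_{\lambda,n,m}(\sigma),F)\,e^{-2t\Delta_{\sigma+\lambda}}+\frac1{8\pi i}\int_{Q+i\mathbb R}\Phi_{n,m}\,e^{-2t\Delta_\alpha}d\alpha .\tag{14}$$

We now continue to a full disc around $\sigma_0$. Let $\Lambda^*=\{\lambda\in\Lambda^+:\sigma_0+\lambda<Q\}$. Choose $\eta\in(0,Q)$ so small that:

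- $E':=(Q^2-\eta^2)/2>E$;
- each $\lambda\in\Lambda^+\cup\Lambda^-$ satisfies either $\sigma_0+\lambda=Q$ or $|\sigma_0+\lambda-Q|>2\eta$.

Then choose $\delta<\eta/2$ such that, for $0<|\sigma-\sigma_0|\le2\delta$ and all $\lambda\in\Lambda^+$ with $\sigma_0+\lambda\le Q$, the function $c_\lambda$ is regular at $\sigma$ and $\sigma+\lambda$ is not a Kac point.

Let $\mathcal C$ be the line $Q+i\mathbb R$ with its segment $|\alpha-Q|\le\eta$ replaced by the left semicircle. For $|\sigma-\sigma_0|\le2\delta$ no pole meets $\mathcal C$. On $\mathcal C$ we have $2\operatorname{Re}\Delta_\alpha\ge E'$.

Take $\sigma$ in the upper right quarter of this disc. There the sum in (14) is over $\Lambda^*$. Move the line to $\mathcal C$. At most one pole is crossed, namely $Q-(\sigma-\sigma_0)$, and only if $Q-\sigma_0\in\Lambda^+$. It contributes a constant times
$$(W_{Q-\sigma_0,n,m}(\sigma),F)\,e^{-t(Q^2-(\sigma-\sigma_0)^2)/2}.$$

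The resulting formula continues $f_{n,m}$ meromorphically to $|\sigma-\sigma_0|\le2\delta$. The only possible pole is $\sigma_0$, and its order is bounded independently of $t$. On the circle $|\sigma-\sigma_0|=\delta$, uniformly,
$$f_{n,m}(\sigma,t)=\sum_{\lambda\in\Lambda^*}(W_{\lambda,n,m}(\sigma),F)\,e^{-2t\Delta_{\sigma+\lambda}}+O(e^{-E't}).\tag{15}$$

**Step 4. Continuation of the remainder estimate.**

Let $\Omega$ be the bounded domain made of three pieces:

- the disc $|\sigma-\sigma_0|<2\delta$;
- a disc containing $I$, with closure in the strip $Q<\operatorname{Re}\sigma<Q+y$;
- a channel joining these discs, with closure in $\{\operatorname{Im}\sigma>0,\ \operatorname{Re}\sigma<Q+y\}$.

Cover $\overline\Omega$ by finitely many discs, on each of which Step 3 uses one fixed contour and one fixed set of residues. These choices do not depend on $n,m$. The residue points and the deformed parts of the contours stay in a fixed compact set of $\alpha$.

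Together with (11), this gives a constant $C_1>0$, **independent of $J$**, and integers $k_J$ with the following property. The function $(\sigma-\sigma_0)^{k_J}\mathcal E_J(\sigma,t)$ is holomorphic on $\Omega$ and bounded there by $C_Je^{C_1t}$. By (13), it is bounded by $C_Je^{-Jt}$ on $I$, after enlarging $C_J$.

The harmonic measure of $I$ in $\Omega\setminus I$ is at least some $\omega>0$ on the circle $|\sigma-\sigma_0|=\delta$. The two-constants theorem [Ra, §4.3] gives, on that circle,
$$|\mathcal E_J(\sigma,t)|\le C_J'\,e^{(C_1-\omega J)t}.$$
Choose $J$ so large that $\omega J-C_1\ge E'$, and so that $2\Delta_{\sigma_0+\lambda}+J>E$ for all $\lambda\in\Lambda^*$. Then, by (15), on the circle,
$$f(\sigma,t)=\sum_{\lambda\in\Lambda^*}\ \sum_{n+m\le J}e^{i(n-m)\theta}\,(W_{\lambda,n,m}(\sigma),F)\,e^{-t(2\Delta_{\sigma+\lambda}+n+m)}+O(e^{-E't}).$$

**Step 5. Integration around the circle.**

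The left side is entire, so its integral is zero. Therefore
$$\sum_{\lambda,n,m}e^{i(n-m)\theta}\,p_{\lambda,n,m}(t)\,e^{-t(2\Delta_{\sigma_0+\lambda}+n+m)}=O(e^{-E't}),$$
where
$$p_{\lambda,n,m}(t)=\operatorname*{Res}_{\sigma=\sigma_0}\Big[(W_{\lambda,n,m}(\sigma),F)\,e^{-2t(\Delta_{\sigma+\lambda}-\Delta_{\sigma_0+\lambda})}\Big]$$
is a polynomial in $t$.

In a finite sum of polynomials times real exponentials that is $O(e^{-E't})$, the polynomial multiplying $e^{-Et}$ vanishes identically when $E<E'$. Evaluate that polynomial at $t=0$. The resulting identity holds for every $\theta$, so its coefficient of $e^{ih\theta}$ is zero. Since $F$ was arbitrary, the proposition follows. ∎

## 4. Proof of Theorem 1 for transcendental $b$

Let $\sigma_0=\alpha_{r,s}$, $N=rs$ and $D=D_{r,s}$. Put
$$Y=\prod_{j=0}^{r-1}\prod_{k=0}^{s-1}\Big(y+jb+\frac kb\Big)>0.$$

### 4.1 Only two values of $\lambda$ matter

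We apply Proposition 2 with $E-2\Delta_{\sigma_0}$ an integer. A given $\lambda$ can contribute only if
$$4(\Delta_{\sigma_0+\lambda}-\Delta_{\sigma_0})=(rb+s/b)^2-(rb+s/b-\lambda)^2$$
is an integer.

For $\lambda\in2Q-2y+\Lambda$, this is a nonconstant polynomial in $y$ over $\mathbb Q(b)$, so it is not an integer. For $\lambda=2jb+2k/b$, it equals $4j(r-j)b^2+4k(s-k)b^{-2}$ plus an integer. This forces $j\in\{0,r\}$ and $k\in\{0,s\}$.

Let $x=\min(rb,s/b)$ and $x'=\max(rb,s/b)$, so that $\sigma_0=Q-x-x'$. The condition $\sigma_0+\lambda<Q$ leaves only $\lambda=0$ and $\lambda=2x$. Moreover
$$2\Delta_{\sigma_0+2x}=2\Delta_{\sigma_0}+2N=\tfrac12\big(Q^2-(x-x')^2\big)<\tfrac12Q^2 .$$

### 4.2 The pole of $w_N$

By (V1), $\det\mathsf G_N$ has a simple zero at $\Delta_{\sigma_0}$, so the kernel there is spanned by $d$. Since $\mathsf G_N$ is symmetric,
$$\mathsf G_N(\Delta)^{-1}=\frac{d\,d^T}{(d^T\mathsf G_N'(\Delta_{\sigma_0})\,d)\,(\Delta-\Delta_{\sigma_0})}+O(1).$$
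Also $\partial_\alpha\Delta_\alpha=(rb+s/b)/2$ at $\sigma_0$. With (V2) this gives
$$w_N(\sigma,\sigma)=\frac{k_0}{\sigma-\sigma_0}\,D+O(1),\qquad k_0=v(D)\Big/\!\!\prod_{\substack{1-r\le j\le r,\ 1-s\le k\le s\\(j,k)\ne(0,0)}}\!\!\Big(jb+\frac kb\Big).\tag{16}$$

At $\sigma=\sigma_0$ the parameters in (V3) satisfy
$$a_1+a_2=(r+1)b+\frac{s+1}b,\qquad a_1-a_2=2y+(r-1)b+\frac{s-1}b .$$
Hence $v(D)^2=Y^2\prod_{j=1}^r\prod_{k=1}^s(jb+k/b)^2$, and
$$k_0^2=\frac{Y^2}{P_1^2}\neq0,\qquad P_1=\prod_{\substack{1-r\le j\le r,\ 1-s\le k\le s\\ \min(j,k)\le0,\ (j,k)\ne(0,0)}}\Big(jb+\frac kb\Big).\tag{17}$$

### 4.3 The null-vector relations

Take $E=2\Delta_{\sigma_0}+N$ and $h=N$ in Proposition 2. The only term is $(\lambda,n,m)=(0,N,0)$. By (16), $\Psi_{\sigma_0}[D,1]=0$. Taking $h=-N$ gives $\Psi_{\sigma_0}[1,D]=0$. Applying $\tilde{\mathbf L}_{-n}$ and $\mathbf L_{-n}$ yields (4).

### 4.4 The higher equation

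Take $E=2\Delta_{\sigma_0}+2N$ and $h=0$. There are two terms, $(0,N,N)$ and $(2x,0,0)$.

Insert (16) in $W_{0,N,N}=\Psi_\sigma[w_N,w_N]$. By (4), the cross terms are regular, and $\Psi_\sigma[D,D]=(\sigma-\sigma_0)\Xi_{r,s}+O((\sigma-\sigma_0)^2)$. So the residue of $W_{0,N,N}$ is $k_0^2\,\Xi_{r,s}$, and
$$k_0^2\,\Xi_{r,s}+\Big(\operatorname*{Res}_{\sigma_0}c_{2x}\Big)\Psi_{\sigma_0+2x}=0.\tag{18}$$

In (10), the factor $\Upsilon(\sigma+x-Q)$ has a simple zero at $\sigma_0$. Using $\Upsilon(Q-u)=\Upsilon(u)$,
$$\operatorname*{Res}_{\sigma_0}c_{2x}=\kappa^{x/b}\,\frac{\Upsilon'(0)\,\Upsilon(x-x')}{\Upsilon'(-x)\,\Upsilon'(-x')}\cdot\frac{\Upsilon(y)\,\Upsilon(y+x+x')}{\Upsilon(y+x)\,\Upsilon(y+x')}.$$
By (8), the last fraction telescopes to $(-1)^NY^2$.

By (9), $\kappa^{x/b}\Upsilon(x-x')\Psi_{\sigma_0+2x}$ is unchanged when $x$ and $x'$ are exchanged. So we may put $x=rb$ and $x'=s/b$, whichever is smaller. Then (17) and (18) give
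$$\Xi_{r,s}=(-1)^{N+1}P_1^2\,\kappa^r\,\frac{\Upsilon'(0)}{\Upsilon'(-rb)}\,\frac{\Upsilon(rb-s/b)}{\Upsilon'(-s/b)}\;\Psi_{\alpha_{-r,s}}.\tag{19}$$

### 4.5 The constant

Iterate (6), and use $\ell(-s+\epsilon)\sim(-1)^s/(s!^2\epsilon)$. This gives
$$\frac{\Upsilon'(0)}{\Upsilon'(-rb)}=\prod_{j=1}^r\ell(-jb^2)\,b^{1+2jb^2},$$
$$\frac{\Upsilon(rb-s/b)}{\Upsilon'(-s/b)}=\frac{(-1)^sb^{2s}}{s!^2}\prod_{j=1}^{r-1}\ell(jb^2-s)\,b^{1+2s-2jb^2}.$$
The two identities for $\ell$ give
$$\ell(-jb^2)\,\ell(jb^2-s)=\frac{(-1)^{s+1}}{\prod_{k=0}^s(jb^2-k)^2},\qquad \ell(-rb^2)=\frac{(-1)^s\,\ell(s-rb^2)}{\prod_{k=0}^{s-1}(rb^2-k)^2}.$$

Let $P_2$ be the product of $jb-k/b$ over $0\le j\le r$ and $0\le k\le s$, omitting $(0,0)$ and $(r,s)$. It has $rs+r+s-1$ factors. Multiplying the formulas above,
$$\kappa^r\,\frac{\Upsilon'(0)}{\Upsilon'(-rb)}\,\frac{\Upsilon(rb-s/b)}{\Upsilon'(-s/b)}=(-1)^{(r-1)(s+1)}\,\hat\mu^{\,r}\,b^{1+2r-2s}\,\frac{\ell(s-rb^2)}{P_2^2}.$$

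Up to signs, the factors of $P_1$ are those of $P_2$ together with two further families:

- $jb-k/b$ for $1\le j<r$ and $1\le k<s$;
- $jb+k/b$ for $0\le j<r$ and $0\le k<s$, with $(j,k)\ne(0,0)$.

These $2rs-r-s$ further factors contain exactly one member of each pair of opposite factors of $\Pi_{r,s}$. Hence $P_1^2=(-1)^{r+s}\,\Pi_{r,s}\,P_2^2$.

The total sign exponent in (19) is $rs+1+r+s+(r-1)(s+1)=2rs+2r$, which is even. So (19) becomes
$$\Xi_{r,s}=\hat\mu^{\,r}\,b^{1+2r-2s}\,\Pi_{r,s}\,\ell(s-rb^2)\,\Psi_{\alpha_{-r,s}}.$$
Since $b(Q-\alpha_{-r,s})=s-rb^2$, this is (2). ∎

## 5. All values of $\gamma$

Passing from generic to arbitrary $\gamma$ by continuity is also the strategy of [BW2]. We need continuity for descendants under both Virasoro algebras, and on the whole $\alpha$-plane, so we prove it here. We start with an estimate of Combes–Thomas type [CT].

**Lemma 3.** *If $\operatorname{Re}\zeta>\beta\ge0$ and $F$ is a test function, then*
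$$\big\|(K+\zeta^2/2)^{-1}F\big\|_{-\beta}\le\frac{2\,\|F\|_{-\beta}}{|\zeta|\,(\operatorname{Re}\zeta-\beta)}.$$

*Proof.* Let $\phi(c)$ be smooth, real and constant near $\pm\infty$, with $|\phi'|\le\beta$. Put $u=e^{\phi}(K+\zeta^2/2)^{-1}F$ and $u'=\partial_cu$. By the description of the form in (L1),
$$\langle e^\phi F,u\rangle=\tfrac12\|u'\|^2+q-\tfrac12\|\phi'u\|^2+i\operatorname{Im}\langle u',\phi'u\rangle+\tfrac12\zeta^2\|u\|^2$$
for some $q\ge0$. Write $\zeta=\zeta_1+i\zeta_2$, multiply by $\bar\zeta$, and take real parts:
$$|\zeta|\,\|e^\phi F\|\,\|u\|\ge\tfrac{\zeta_1}2\|u'\|^2-|\zeta_2|\beta\|u'\|\|u\|+\tfrac{\zeta_1}2(|\zeta|^2-\beta^2)\|u\|^2.$$
Minimising over $\|u'\|$, the right side is at least
$$\frac{|\zeta|^2(\zeta_1^2-\beta^2)}{2\zeta_1}\|u\|^2\ge\frac{|\zeta|^2(\zeta_1-\beta)}2\|u\|^2.$$
Now let $\phi$ increase to $\beta|c|$. ∎

**Proposition 4.** *Fix $\nu,\tilde\nu$ and a test function $F$. The entire function $H_\gamma(a)=(\Psi_{Q-a,\nu,\tilde\nu},F)$ depends continuously on $\gamma\in(0,2)$, locally uniformly in $a\in\mathbb C$.*

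*Proof.* Let $\gamma$ range over a compact interval $[\gamma_1,\gamma_2]\subset(0,2)$, and put $\epsilon=\gamma_1/8$. All constants below are uniform in $\gamma$.

*Estimates.* With $n$ and $\chi$ as in (L3), put
$$\psi=e^{-ac}\chi,\qquad \zeta=a\sqrt{1-2n/a^2},\qquad S_t=e^{-t\zeta^2/2}e^{-tK},\qquad g=S_1\psi-\psi.$$
The formula in (L1) defines $e^{-tK}$ on each $\mathcal H_\beta$, with norm at most $\mathbb E\,e^{|\beta B_t|}\le2e^{\beta^2t/2}$. Without the potential, $S_t$ would fix $\psi$. Therefore
$$g=-e^{-\zeta^2/2}\,e^{-ac}\,\mathbb E_\varphi\big[e^{-aB_1}\chi(\varphi_1)\,(1-e^{-\mu e^{\gamma c}Z_1})\big].$$
Use $1-e^{-u}\le\min(1,u^{1/4})$, Hölder's inequality, and $\mathbb EZ_1\le C$. For bounded $a$ we get
$$\|g(c,\cdot)\|_{L^2(\mathbb P)}\le Ce^{-c\operatorname{Re}a}\min(1,e^{2\epsilon c}).$$
For $\operatorname{Re}a>0$, set $\beta=\operatorname{Re}a-\min(\epsilon,\operatorname{Re}a)$. Then, for bounded $a$,
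$$\|g\|_\beta\le C(\operatorname{Re}a)^{-1/2}.\tag{20}$$

The difference $\zeta-a$ is a series in odd powers of $1/a$ with real coefficients. Hence $|\operatorname{Re}(\zeta-a)|\le C\operatorname{Re}a/|a|^2$ for large $|a|$. So there is $\rho_0$ such that, on the region $\mathcal R=\{\operatorname{Re}a>0,\ |a|>\rho_0\}$,
$$\operatorname{Re}\zeta-\beta\ge\tfrac12\min(\epsilon,\operatorname{Re}a).\tag{21}$$

*A formula on $\mathcal R$.* Since $S_{t+1}\psi-S_t\psi=S_tg$, we have
$$\int_T^{T+1}S_t\psi\,dt=\int_0^1S_t\psi\,dt+\int_0^TS_tg\,dt .$$
For real $a>\rho_0$, we have $|(S_tg,F)|\le Ce^{-t(\zeta^2-\beta^2)/2}$, which is integrable by (21). Let $T\to\infty$, and use (L3) and the symmetry of $e^{-tK}$. For large real $a$ this gives
$$H_\gamma(a)=\int_0^1(S_t\psi,F)\,dt+\big(g,(K+\zeta^2/2)^{-1}F\big).\tag{22}$$
By Lemma 3 and the estimates above, the right side is holomorphic on the connected set $\mathcal R$. So (22) holds on all of $\mathcal R$.

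*Continuity for real $a>\rho_0$.* The variable $Z_t$ is continuous in probability as a function of $\gamma$. (Subcritical chaos is in fact analytic in $\gamma$ [JSW].) By dominated convergence, $(S_t\psi,F)$ is continuous in $\gamma$. The last term of (22) equals $\int_0^\infty(S_{t+1}\psi-S_t\psi,F)\,dt$, and its integrand has the uniform exponential bound above. Hence $H_\gamma(a)$ is continuous in $\gamma$.

*Local boundedness.* Fix $\rho>\rho_0$. By (20)–(22) and Lemma 3,
$$|H_\gamma(a)|\le C|\operatorname{Re}a|^{-3/2}$$
on the right half of the circle $|a|=\rho$. The coefficient $R(Q+a)$ is bounded on that half-circle. So (5) gives the same estimate on the left half.

On the circle, $|a^2+\rho^2|=2\rho|\operatorname{Re}a|$. Thus the entire function $(a^2+\rho^2)^2H_\gamma(a)$ is bounded there, uniformly in $\gamma$. By the maximum principle, and since $\rho$ is arbitrary, the family $(H_\gamma)$ is locally bounded on $\mathbb C$.

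Vitali's theorem now turns continuity on the ray $a>\rho_0$ into locally uniform continuity on $\mathbb C$. ∎

**End of the proof of Theorem 1.** Pair both sides of (2) with a test function $F$.

The left side is a linear combination of derivatives $H_\gamma'(rb+s/b)$. Its coefficients are continuous in $\gamma$ by (V1). So it is continuous in $\gamma$ by Proposition 4.

On the right side, $(\Theta_{Q-a},F)=\ell(ba)\,(\Psi_{Q-a},F)$ is entire in $a$. It is jointly continuous in $(\gamma,a)$ away from the poles of $\ell(ba)$. By Cauchy's formula on small circles around those poles, it is jointly continuous everywhere.

Both sides of (2) are therefore continuous in $\gamma$. By §4 they agree on the dense set of transcendental $\gamma$, so they agree for all $\gamma\in(0,2)$. The same argument extends (4). ∎
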